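\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}

\title{Generic finite-time singularities in the Ericksen--Leslie model\\ with arbitrary Frank constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Ericksen--Leslie system with arbitrary positive Frank constants and a general dissipative Leslie stress. In the whole space and in strictly star-shaped domains, every strong solution with nonzero Hopf invariant breaks down in finite time. In every smooth bounded domain, breakdown before any prescribed time occurs on an open and dense subset of the energy closure of the smooth data. For a suitable smooth time-periodic anchoring, all strong solutions break down. These results rest on a small-energy regularity theorem for the Oseen--Frank energy, which holds up to the boundary and requires neither minimality nor a monotonicity formula.

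\medskip\noindent
\emph{Keywords: Liquid crystal, Ericksen--Leslie equation, Oseen--Frank energy, blow-up, small-energy regularity}

\noindent\emph{MSC (2020): 35Q35, 35B44, 35B65, 58E20, 76A15}
\end{abstract}
\tableofcontents

\section{Introduction}
Generalized solutions are needed where classical solutions cease to exist. For many equations of fluid dynamics, it is unknown whether this ever happens. The article at hand settles this question for the three-dimensional \emph{Ericksen--Leslie system} with the full \emph{Oseen--Frank energy}.

The model of Ericksen and Leslie~\cite{Er,Le} describes a nematic liquid crystal by a velocity field and a unit vector field, the director. The elastic energy weights splay, twist, and bend of the director by three Frank constants, which differ in real materials. For this energy, Lasarzik~\cite{La1,La2} constructed global measure-valued solutions and showed that they agree with a strong solution during its lifespan. Related solution concepts are studied in~\cite{LR}. Local strong solutions in $\R^3$ are constructed in~\cite{HLX,WW}.

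The examples of singularities that motivate this theory concern the simplified system with equal Frank constants. Huang, Lin, Liu, and Wang~\cite{HLLW} gave two three-dimensional examples. One is axisymmetric, and the other has small energy and nonzero Hopf invariant. The second follows the idea of Chen and Ding~\cite{CD} for the harmonic map heat flow. Planar examples are due to Lai, Lin, Wang, Wei, and Zhou~\cite{LLWWZ}.

The topological argument of~\cite{CD,HLLW} requires that an approximate equilibrium of small energy be almost constant. For equal constants, this follows from the monotonicity formula, as in the work of Schoen~\cite{Sc}. No such formula is known for unequal constants. The small-energy theorems of Hardt, Kinderlehrer, and Lin~\cite{HKL}, Contreras and Lamy~\cite{CL}, and Dai, Fu, Wang, and Wang~\cite{DFWW} avoid it, but they concern minimizers. They do not apply to the time slices of a flow.

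In this article, we prove small-energy regularity for arbitrary $H^2$ director fields with a small molecular field (Theorem~\ref{thm:reg}). There is no restriction on the Frank constants. We deduce that singularities form for all topologically nontrivial data (Theorem~\ref{thm:hopf}), for generic data (Theorem~\ref{thm:gen}), and, under a periodic anchoring, for all data (Theorem~\ref{thm:all}). To our knowledge, these are the first such results in three dimensions for general Frank constants.

Monotonicity is replaced by a counting argument. A minimal counterexample concentrates its energy on a set of finite length, which carries a divergence-free stress of positive trace. Each director field is continuous, so this set must develop a gap at some smaller scale. No force is transmitted through the gap. The set therefore has at least two strands next to it, and one of them carries at most half of the energy. Repeating this step contradicts the minimality of the counterexample.

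We also want to mention the work of Lin~\cite{Lin}, from which we take the use of defect measures and their stresses. The two facts on divergence-free measures that we prove along the way are elementary relatives of the theorem of De Philippis and Rindler~\cite{DPR}.

\subsection{Outline of the paper}
Section~\ref{sec:model} introduces the model and states the results. Section~\ref{sec:est} provides basic estimates for director fields. Small-energy regularity is proved in Section~\ref{sec:reg}, and the three theorems on singularities in Section~\ref{sec:sing}. Section~\ref{sec:add} contains two consequences for the static problem.

\subsection{Notation}
Unless stated otherwise, $\Omega\subset\R^3$ is a smooth bounded domain with outer normal $n$. It is \emph{strictly star-shaped} if $x\cdot n>0$ on $\partial\Omega$. We write $(\nabla d)_{ij}=\partial_jd_i$ and $\partial_Xd=(X\cdot\nabla)d$. The divergence of a matrix is taken row by row. For $a\in\Sp$, we set $P_a=I-a\otimes a$.

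The $L^2(\Omega)$ norm and inner product are $\|\cdot\|$ and $(\cdot,\cdot)$. An index $\sigma$ on a function space indicates solenoidal fields. Balls $B_r(x)$ are open, and $\Ha$ is the one-dimensional Hausdorff measure. By $\osc_Ad$ we denote the diameter of the set of values that $d$ takes in $A\cap\Omega$. The letters $c,C$ denote positive constants that may change from line to line.

\section{Model and main results}\label{sec:model}
\subsection{Governing equations}
We use the formulation of~\cite{La1} without external force,
\begin{subequations}\label{EL}
\begin{align}
\partial_tv+(v\cdot\nabla)v+\nabla p+\di T^E-\di T^L&=0,&\di v&=0,\label{mom}\\
e+\lambda P_dDd+m&=0,&|d|&=1,\label{dir}
\end{align}
\end{subequations}
with $v=0$ and $d=b$ on $\partial\Omega$. The anchoring $b$ is smooth and $\Sp$-valued. Here $D=(\nabla v)_{\rm sym}$ and $e=\partial_td+(v\cdot\nabla)d-(\nabla v)_{\rm skw}d$. The free energy potential $W(h,S)$ determines the \emph{molecular field} $m$ and the Ericksen stress by
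\begin{equation}\label{m}
q=W_h(d,\nabla d)-\di W_S(d,\nabla d),\qquad m=P_dq,\qquad T^E=\nabla d^TW_S(d,\nabla d).
\end{equation}
The Leslie stress is
\begin{align*}
T^L={}&\mu_1(d\cdot Dd)\,d\otimes d+\mu_4D+(\mu_5+\mu_6)(d\otimes Dd)_{\rm sym}\\
&+(\mu_2+\mu_3)(d\otimes e)_{\rm sym}+\lambda(d\otimes Dd)_{\rm skw}+(d\otimes e)_{\rm skw}.
\end{align*}
Our only assumption on its coefficients concerns the dissipation
\begin{align*}
\mathcal D={}&\mu_4|D|^2+(\mu_1+\mu_5+\mu_6)(d\cdot Dd)^2+\big(\mu_5+\mu_6-\lambda(\mu_2+\mu_3)\big)|P_dDd|^2\\
&+(\lambda-\mu_2-\mu_3)\,m\cdot Dd+|m|^2.
\end{align*}
We require that $\mathcal D\ge2\alpha(|D|^2+|m|^2)$ for some $\alpha>0$, all trace-free symmetric $D$, all $d\in\Sp$, and all $m\perp d$. This holds, for example, if $\mu_1\ge0$, $\mu_4>0$, $\mu_5+\mu_6\ge\lambda^2$, and Parodi's relation $\lambda=\mu_2+\mu_3$ is satisfied.

\subsection{The Oseen--Frank energy}
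Let $K_1,K_2,K_3>0$ be arbitrary and $\kappa=\min_iK_i$. We define $W$ by
\begin{equation}\label{W}
2W(d,\nabla d)=\kappa|\nabla d|^2+(K_1-\kappa)(\di d)^2+(K_2-\kappa)(d\cdot\curl d)^2+(K_3-\kappa)|d\times\curl d|^2.
\end{equation}
For unit vector fields, the right-hand side equals
\[
K_1(\di d)^2+K_2(d\cdot\curl d)^2+K_3|d\times\curl d|^2+\kappa\big(\tr((\nabla d)^2)-(\di d)^2\big).
\]
The last term is a null Lagrangian. It does not affect $m$ and only changes the pressure in~\eqref{EL}. The potential $W$ is a polynomial in $h$ and a quadratic form in $S$, and $\frac\kappa2|S|^2\le W(h,S)\le C|S|^2$ for $|h|\le1$. The total energy is
\[
\E(v,d)=\tfrac12\|v\|^2+\int_\Omega W(d,\nabla d)\,dx.
\]

\begin{theorem}[Small-energy regularity]\label{thm:reg}
For every $\eta>0$, there is $\eps\in(0,1)$, depending only on $\eta$, $\Omega$, $b$, and the Frank constants, with the following property. Let $B=B_r(x)$, and let $d\in H^2(\Omega\cap B;\Sp)$ be continuous on $\overline{\Omega\cap B}$ with $d=b$ on $\partial\Omega\cap B$. If
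\begin{equation}\label{small}
\int_{\Omega\cap B}|\nabla d|^2\,dx\le\eps r\qquad\text{and}\qquad r\Big(1+\int_{\Omega\cap B}|m|^2\,dx\Big)\le\eps^2,
\end{equation}
then $\osc_{B_{r/2}(x)}d\le\eta$.
\end{theorem}

The regularity of $d$ is used only qualitatively: $\eps$ depends neither on its $H^2$ norm nor on its modulus of continuity. For small $\eta$, Proposition~\ref{prop:H2} turns the conclusion into an $H^2$ estimate.

\subsection{Strong and generalized solutions}
\begin{definition}[Strong solution]
A strong solution on $[0,T]$ is a solution of~\eqref{EL} with
\[
v\in H^1(0,T;L^2_\sigma)\cap L^2(0,T;H^2\cap H^1_0),\qquad d\in H^1(0,T;H^1)\cap L^2(0,T;H^3).
\]
For $\Omega=\R^3$, we fix $a\in\Sp$ and require this regularity of $d-a$ instead of $d$.
\end{definition}

The director of a strong solution is continuous in time with values in $H^2$, and hence continuous in space and time. Testing~\eqref{mom} with $v$ and~\eqref{dir} with $m$, and using $\di T^E=\nabla W-\nabla d^Tm$, gives $\frac{d}{dt}\E+\int_\Omega\mathcal D\,dx=\int_{\partial\Omega}\partial_tb\cdot W_Sn$. Since $\|\nabla v\|^2=2\|D\|^2$, it follows that
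\begin{equation}\label{energy}
\frac{d}{dt}\E+\alpha\big(\|\nabla v\|^2+\|m\|^2\big)\le\int_{\partial\Omega}\partial_tb\cdot W_Sn.
\end{equation}
The anchoring is independent of time except in Theorem~\ref{thm:all}. We write $\E_0$ for the initial energy.

\begin{definition}[Generalized solution]\label{def:gen}
Let $v\in L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;H^1_0)$ and $d\in L^\infty(0,T;H^1(\Omega;\Sp))$ be weakly continuous in $L^2$ on $[0,T)$, with $d=b$ on $\partial\Omega$. The pair is a generalized solution of class $N\in\mathbb N$ if there are $m\in L^2(0,T;L^2)$ and matrix-valued measures $M_t$ such that:
\begin{itemize}
\item the equations~\eqref{EL} hold in distributions, with this $m$ and with $M_t$ in place of $T^E$;
\item for almost every $t$, we have $|M_t|(\Omega)\le N(1+\E_0)$ and
\begin{equation}\label{enin}
\E(v(t),d(t))+\alpha\int_0^t\big(\|\nabla v\|^2+\|m\|^2\big)\,ds\le\E_0.
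\end{equation}
\end{itemize}
A time $t_0\in(0,T)$ is \emph{regular} if it has a neighborhood $I$ such that $d$ is continuous on $\overline\Omega\times I$ and, for almost every $t\in I$, $d(t)$ belongs to $H^2$ and $m(t)$ is given by~\eqref{m}. Otherwise, $t_0$ is \emph{singular}.
\end{definition}

This class is deliberately wide. It contains strong solutions, weak solutions with energy inequality, and the measure-valued solutions with energy inequality from~\cite{La1}.

\subsection{Singularities}
Let $\Omega$ be $\R^3$ or strictly star-shaped. A continuous director that equals $a\in\Sp$ at infinity or on $\partial\Omega$ defines a map $\mathbb S^3\to\Sp$. Its class in $\pi_3(\Sp)=\mathbb Z$ is the \emph{Hopf invariant}.

\begin{theorem}[Topologically nontrivial data]\label{thm:hopf}
Let $(v,d)$ be a strong solution on $[0,T]$ whose initial director has nonzero Hopf invariant.
\begin{enumerate}
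\item[(i)] If $\Omega=\R^3$, then $T\le C\E_0^2$.
\item[(ii)] If $\Omega$ is strictly star-shaped and $b\equiv a$, then $T\le C\log(1+\E_0^2)$.
\end{enumerate}
The constant $C$ is independent of the solution.
\end{theorem}

For an arbitrary domain and anchoring, let $\mathcal S$ be the set of all pairs $(v,d)\in C^\infty_{c,\sigma}(\Omega)\times C^\infty(\overline\Omega;\Sp)$ with $d=b$ on $\partial\Omega$. We assume that $\mathcal S$ is not empty and denote its closure in $L^2\times H^1$ by $\mathcal X$.

\begin{theorem}[Generic data]\label{thm:gen}
Let $\Omega$ be a smooth bounded domain.
\begin{enumerate}
\item[(i)] For every $T>0$, there is an open and dense set of initial data in $\mathcal X$ for which no strong solution exists on $[0,T]$. In particular, smooth data with this property are dense in $\mathcal X$.
\item[(ii)] There is a dense $G_\delta$ set of initial data in $\mathcal X$ for which every generalized solution has infinitely many singular times, accumulating at $t=0$.
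\end{enumerate}
\end{theorem}

\begin{theorem}[All data]\label{thm:all}
Let $\Omega$ be strictly star-shaped. There is a smooth time-periodic anchoring $b$, of degree zero at every time, such that every strong solution on $[0,T]$ satisfies $T\le C\log(2+\E_0)$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:hopf} requires neither smallness nor symmetry. The exponent in (i) is dictated by scaling, since dilating a solution by $\rho$ multiplies its energy by $\rho$ and its lifespan by $\rho^2$.
\end{remark}

\begin{remark}
Genericity refers to the energy topology, not to a stronger one. Our proofs do not locate the singularities or describe their profile. They also do not decide whether the velocity becomes unbounded.
\end{remark}

\section{Estimates for director fields}\label{sec:est}
In this section and the next, there is no time variable. We extend $b$ to a function in $C_c^\infty(\R^3;\R^3)$. Constants may depend on $\Omega$, $b$, and the Frank constants.

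\subsection{The stress identity}
Define $\mathsf T(h,S)=W(h,S)I-S^TW_S(h,S)$. Since $W$ is quadratic in $S$ and the dimension is three,
\begin{equation}\label{trace}
\tr\mathsf T=3W-2W\ge\tfrac\kappa2|S|^2,\qquad|\mathsf T|\le C|S|^2\qquad(|h|=1).
\end{equation}
For $d\in H^2(\Omega;\Sp)$, the chain rule gives $\di\mathsf T(d,\nabla d)=\nabla d^Tq=\nabla d^Tm$. Thus, for $X\in C^1(\overline\Omega;\R^3)$,
\begin{equation}\label{stress}
\int_\Omega\mathsf T:\nabla X\,dx=-(m,\partial_Xd)+\int_{\partial\Omega}\big(W\,X\cdot n-\partial_Xd\cdot W_Sn\big).
\end{equation}

\begin{proposition}\label{prop:stress}
Let $d\in H^2(\Omega;\Sp)$ with $d=b$ on $\partial\Omega$.
\begin{enumerate}
\item[(i)] If $X\cdot n=0$ on $\partial\Omega$, then
\begin{equation}\label{tang}
\Big|\int_\Omega\mathsf T:\nabla X\,dx\Big|\le C\int_\Omega|\nabla X||\nabla d|+|X|(1+|\nabla d|)(|m|+|\nabla d|)\,dx.
\end{equation}
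Here $d$ need only be defined near the support of $X$.
\item[(ii)] If $\Omega$ is strictly star-shaped, then, with $C$ independent of $b$,
\begin{equation}\label{poho}
\|\nabla d\|^2+\|\partial_nd\|^2_{L^2(\partial\Omega)}\le C\big(\|m\|^2+\|\nabla_{\rm tan}b\|^2_{L^2(\partial\Omega)}\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The field $\psi=P_d\partial_Xb$ equals $\partial_Xd$ on $\partial\Omega$. Since $\psi\perp d$,
\[
\int_{\partial\Omega}\psi\cdot W_Sn=\int_\Omega W_S:\nabla\psi+\psi\cdot(W_h-m)\,dx.
\]
We have $|\psi|\le C|X|$ and $|\nabla\psi|\le C|\nabla X|+C|X|(1+|\nabla d|)$. Inserting this into~\eqref{stress} gives~\eqref{tang}.

(ii) This is the Pohozaev argument in the form used by Knops and Stuart~\cite{KS}. Take $X=x$ and write $\nabla d=\nabla_{\rm tan}b+\partial_nd\otimes n$ on $\partial\Omega$. The part of the boundary integrand in~\eqref{stress} that is quadratic in $\partial_nd$ equals $-(x\cdot n)W(d,\partial_nd\otimes n)\le-c|\partial_nd|^2$. The remainder is bounded by $C|\nabla_{\rm tan}b|(|\partial_nd|+|\nabla_{\rm tan}b|)$. Now~\eqref{trace} and Young's inequality give~\eqref{poho}.
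\end{proof}

\subsection{Fields of small oscillation}
For $a\in\Sp$, consider the operator with constant coefficients
\[
L_aw=P_a\di W_S(a,P_a\nabla w)+(a\cdot\Delta w)a.
\]
Its quadratic form is $2W(a,P_aS)+|S^Ta|^2\ge\min\{\kappa,1\}|S|^2$. Linear elliptic theory (see~\cite{GM}) therefore yields, uniformly in $a$,
\begin{equation}\label{lin}
\|\nabla^2w\|\le C\|L_aw\|\qquad\text{for }w\in H^2\cap H_0^1(\Omega;\R^3).
\end{equation}
Differentiating $|d|=1$ gives $d\cdot\partial_i\partial_jd=-\partial_id\cdot\partial_jd$. Together with~\eqref{m}, this shows
\begin{equation}\label{pde}
|(L_{d(x)}d)(x)+m(x)|\le C|\nabla d(x)|^2\qquad\text{for almost every }x.
\end{equation}

\begin{proposition}\label{prop:H2}
There are $\eta_0,r_0>0$ with the following property. Let $B=B_r(x)$ with $r\le r_0$, and let $d\in H^2(\Omega\cap B;\Sp)$ with $d=b$ on $\partial\Omega\cap B$. If $\osc_Bd\le\eta_0$, then
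\[
\|\nabla^2d\|_{L^2(\Omega\cap B_{r/2}(x))}\le C\big(r^{-1}\|\nabla d\|_{L^2(\Omega\cap B)}+\|m\|_{L^2(\Omega\cap B)}+1\big).
\]
\end{proposition}

\begin{proof}
Take $r_0\le\eta_0$ small and set $B'=B_{3r/4}(x)$. We may assume that $B'$ meets $\Omega$. If $B'\subset\Omega$, let $u$ be $d-b$ minus its mean over $B'$. Otherwise, let $u=d-b$. In the second case, the extension of $u$ by zero vanishes on a fixed fraction of $B$. In both cases, $|u|\le C\eta_0$ and $\|u\|_{L^2(\Omega\cap B')}\le Cr\|\nabla u\|_{L^2(\Omega\cap B)}$.

Let $\zeta\in C_c^\infty(B')$ be a standard cutoff for $B_{r/2}(x)$, and let $a$ be a value of $d$. By~\eqref{pde},
\[
|L_au|\le C\big(\eta_0|\nabla^2u|+|\nabla u|^2+|m|+1\big).
\]
We apply~\eqref{lin} to $\zeta^2u$. With norms taken over $\Omega\cap B$, this gives
\[
\|\zeta^2\nabla^2u\|_{L^2}\le C\big(\eta_0\|\zeta^2\nabla^2u\|_{L^2}+\|\zeta\nabla u\|_{L^4}^2+r^{-1}\|\nabla u\|_{L^2}+\|m\|_{L^2}+1\big).
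\]
Since $\zeta u=0$ on $\partial\Omega$, an integration by parts in $\int\zeta^4|\nabla u|^4$ shows
\[
\|\zeta\nabla u\|_{L^4}^2\le C\eta_0\big(\|\zeta^2\nabla^2u\|_{L^2}+r^{-1}\|\nabla u\|_{L^2}\big).
\]
For small $\eta_0$, the second derivatives on the right-hand sides can be absorbed.
\end{proof}

\section{Small-energy regularity}\label{sec:reg}
\subsection{A minimal counterexample and its blow-ups}
It suffices to prove Theorem~\ref{thm:reg} for $\eta\le\eta_0$. Suppose that it fails for a sequence $\eps_k\to0$, with fields $d_k$ and molecular fields $m_k$. We call a set \emph{rough} (for $d_k$) if the oscillation of $d_k$ on it exceeds $\eta$.

For fixed $k$, consider all balls inside the original one on which the assertion fails. Since $d_k$ is uniformly continuous, the infimum of their radii is positive. Choose such a ball $B^k=B_{r_k}(x_k)$ with $r_k$ less than twice the infimum, and set
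\[
\sigma_k=\eps_k^{-1}|\nabla d_k|^2\,dx\quad\text{on }\Omega\cap B^k.
\]
Then $\sigma_k(B^k)\le r_k\le\eps_k^2$, and $B_{r_k/2}(x_k)$ is rough. The second condition in~\eqref{small} passes to smaller balls. Hence, for every $B_\rho(y)\subset B^k$ with $\rho\le r_k/2$,
\begin{equation}\label{min}
\sigma_k(B_\rho(y))\le\rho\quad\Longrightarrow\quad B_{\rho/2}(y)\text{ is not rough}.
\end{equation}

\begin{definition}[Blow-up]
A blow-up consists of a subsequence, points $y_k$, radii $0<\rho_k\le r_k$, and a convex open set $U\subset\R^3$ such that:
\begin{itemize}
\item for every compact $A\subset U$, the set $y_k+\rho_kA$ lies in $B^k$ for large $k$;
\item the measures $A\mapsto\rho_k^{-1}\sigma_k(y_k+\rho_kA)$ converge weakly$^*$ in $U$ to a finite measure $\sigma$;
\item the domains $\Omega_k=(\Omega-y_k)/\rho_k$ converge locally smoothly to a set $G$, which is $\R^3$, an open half-space, or empty.
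\end{itemize}
Its \emph{concentration set} is
\[
\Sigma=\big\{x\in U:\ \sigma(\overline B_t(x))\ge t\text{ whenever }0<t\le\tfrac12\text{ and }\overline B_t(x)\subset U\big\}.
\]
The blow-up is \emph{balanced} if $U\subset G$ or $\Sigma\subset\partial G$.
\end{definition}

The convergences hold along a subsequence whenever the rescaled measures are bounded. The set $\Sigma$ is closed in $U$ and contained in $\overline G$. Let $\nu$ be the restriction of $\sigma$ to $\Sigma$. By the density theorem~\cite[Theorem~6.9]{Ma},
\begin{equation}\label{length}
\Ha(A)\le C\nu(A)\qquad\text{for all Borel sets }A\subset\Sigma.
\end{equation}
Within a blow-up, roughness refers to the rescaled field $\tilde d_k(x)=d_k(y_k+\rho_kx)$.

\begin{proposition}\label{prop:blow}
Every blow-up has the following properties.
\begin{enumerate}
\item[(i)] A compact subset of $U\setminus\Sigma$ is not rough for large $k$. An open ball that meets $\Sigma$ is rough for large $k$.
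\item[(ii)] $\liminf_{t\to0}\nu(\overline B_t(x))/t\ge1$ for every $x\in\Sigma$.
\item[(iii)] If the blow-up is balanced, there is a matrix-valued measure $R$ on $U$ with
\begin{equation}\label{R}
\di R=0,\qquad|R|\le C\nu,\qquad\tr R\ge\tfrac\kappa2\nu.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $U$ meets $G$. Extend $d_k$ by $b$ outside $\Omega$. The gradient of the rescaled extension is $O(\rho_k)=O(\eps_k^2)$ there. By~\eqref{small}, the molecular field $\tilde m_k$ of $\tilde d_k$ has $L^2$ norm at most $\eps_k$. Let $a_k$ be the mean of $\tilde d_k$ over a fixed ball compactly contained in $U$, and put
\[
w_k=\eps_k^{-1/2}(\tilde d_k-a_k).
\]
These functions are bounded in $H^1_{\rm loc}(U)$.

If a ball is not rough, Proposition~\ref{prop:H2} bounds $w_k$ in $H^2$ on the intersection of $\Omega_k$ with a smaller ball. Thus, $w_k$ is bounded in $W^{1,6}$ near the center. By~\eqref{min}, this applies near every point of $U\setminus\Sigma$. Hence $w_k$ is uniformly bounded on compact subsets of $U\setminus\Sigma$, which proves the first part of (i). Conversely, suppose that a ball containing $x\in U$ is not rough along a subsequence. The $W^{1,6}$ bound gives $\sigma(\overline B_t(x))\le Ct^2$ for small $t$, so $x\notin\Sigma$. This completes (i).

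Pass to a subsequence with $a_k\to a\in\Sp$ and $w_k\rightharpoonup w$ in $H^1_{\rm loc}(U)$. The preceding bounds imply $\nabla w_k\to\nabla w$ in $L^2_{\rm loc}(U\setminus\Sigma)$. The constraint $|\tilde d_k|=1$ gives $P_a\nabla w=\nabla w$, and $w$ is constant on $U\setminus G$. Dividing~\eqref{pde} by $\eps_k^{1/2}$, we obtain $L_aw=0$ in $(U\cap G)\setminus\Sigma$.

A set of finite length in $\R^3$ has zero $2$-capacity~\cite[Section~4.7]{EG}. Therefore, $L_aw=0$ holds weakly in all of $U\cap G$. It follows that $w$ is smooth up to $U\cap\partial G$. Since $\sigma=|\nabla w|^2dx+\nu$ and $\nabla w$ is locally bounded, (ii) follows.

Along a further subsequence, the normalized stresses $\mathsf T(\tilde d_k,\nabla w_k)$ on $\Omega_k$ converge weakly$^*$ to $\mathsf T(a,\nabla w)\,dx+R$, where $R$ is concentrated on $\Sigma$. The two inequalities in~\eqref{R} follow from~\eqref{trace}. Let $X\in C_c^\infty(U;\R^3)$ be tangent to $\partial G$, and approximate it in $C^1$ by fields $X_k$ tangent to $\partial\Omega_k$. After rescaling, \eqref{tang} gives
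\[
\Big|\int_{\Omega_k}\mathsf T(\tilde d_k,\nabla\tilde d_k):\nabla X_k\Big|\le C\int_{\Omega_k\cap\operatorname{supp}X_k}\rho_k|\nabla\tilde d_k|+(\rho_k+|\nabla\tilde d_k|)(|\tilde m_k|+\rho_k|\nabla\tilde d_k|)=O(\eps_k^{3/2}).
\]
The smooth part satisfies $\int\mathsf T(a,\nabla w):\nabla X=0$. Indeed, its divergence in $G$ is $-\nabla w^TL_aw=0$, and $\partial_Xw=0$ on $\partial G$. Dividing the last display by $\eps_k$, we conclude that
\[
\int\nabla X:dR=0\qquad\text{for all $X$ tangent to }\partial G.
\]

If $U\subset G$, this proves (iii). If $\emptyset\ne\Sigma\subset\partial G$, choose coordinates with $\partial G=\{x_3=0\}$. The fields $\phi e_1$ and $\phi e_2$ show that the first two rows of $R$ are divergence free. The fields $x_3\phi e_3$ show that $R_{33}=0$. Replacing the third row by zero thus preserves the trace and gives~\eqref{R}.
\end{proof}

\begin{proposition}\label{prop:proj}
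In a balanced blow-up, let $V$ be an open ball that meets $\Sigma$, with $\overline V\subset U$. Then the projection of $\Sigma\cap V$ onto one of the coordinate axes has positive Lebesgue measure.
\end{proposition}

\begin{proof}
Suppose not, and let $\phi\in C_c^\infty(V)$. The projection of $\Sigma\cap\operatorname{supp}\phi$ onto the $i$-th axis is a compact null set. There are smooth functions $g_j\to0$, uniformly, with $g_j'=1$ on this set. Testing $\di R=0$ with $\phi\,g_j(x_i)e_i$ and letting $j\to\infty$ gives $\int\phi\,dR_{ii}=0$. Summing over $i$, we find $\nu(V)=0$. This contradicts Proposition~\ref{prop:blow}(ii).
\end{proof}

\subsection{Crossings}
Fix a coordinate direction, labeled as the first one. We write $x=(x_1,x')$ and $\pi(x)=x_1$. The \emph{nodes} of an interval are the midpoints of the twenty equal parts into which it is divided.

\begin{definition}[Crossing]
A crossing consists of a subsequence and cylinders $Q_k=J_k\times Z_k\subset B^k$, where $J_k$ is an open interval of length $\ell_k\le r_k$ and $Z_k\subset\R^2$ is an open disc, such that:
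\begin{enumerate}
\item[(C1)] no ball of radius $\ell_k$ centered on $J_k\times\partial Z_k$ is rough;
\item[(C2)] for each node $s$ of $J_k$, some ball of radius $\ell_k/100$ centered in $\{s\}\times Z_k$ is rough.
\end{enumerate}
Its \emph{weight} is $\Theta=\limsup_k\sigma_k(Q_k)/\ell_k$.
\end{definition}

By (C1), the center $y$ of a ball in (C2) has distance at least $\ell_k/2$ from the lateral boundary. Thus, $B_{\ell_k/50}(y)\subset Q_k$, and~\eqref{min} shows that every crossing satisfies
\begin{equation}\label{lower}
\Theta\ge\tfrac1{50}.
\end{equation}

\begin{proposition}[Construction of crossings]\label{prop:cross}
Consider a blow-up, an open interval $I$, and an open set $Z\subset\R^2$ with $I\times Z\subset U$. Let $\theta$ be the density of the absolutely continuous part of the measure $A\mapsto\sigma(A\times Z)$ on $I$. Almost every $s\in I$ has the following property. If $\Sigma\cap(\{s\}\times Z)$ contains at least $j\ge1$ points and $\Theta'>\theta(s)/j$, then there is a crossing of weight at most $\Theta'$. It has the form $Q_k=y_k+\rho_kQ$ with $\overline Q\subset I\times Z$.
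\end{proposition}

\begin{proof}
Let $Z'$ range over the countably many discs with rational center and radius whose closure lies in $Z$. Almost every $s$ satisfies the following three conditions.
\begin{itemize}
\item The slice $\Sigma\cap(\{s\}\times Z)$ is finite, by~\eqref{length} and~\cite[Theorem~7.7]{Ma}.
\item The measure $A\mapsto\sigma(A\times Z)$ has derivative $\theta(s)$ at $s$, and each measure $A\mapsto\sigma(A\times\overline{Z'})$ has a finite derivative there.
\item The point $s$ is a density point of each set $\pi(\Sigma\cap(I\times Z'))$ to which it belongs.
\end{itemize}
Surround $j$ points of the slice by discs $Z'$ with disjoint closures whose boundaries avoid the slice. For one of them, the derivative is at most $\theta(s)/j$. Set $Q=(s-\ell/2,s+\ell/2)\times Z'$. For small $\ell$, we have $\sigma(\overline Q)\le\Theta'\ell$.

For small $\ell$, the closed $2\ell$-neighborhood of $\{s\}\times\partial Z'$ lies in $U\setminus\Sigma$. Moreover, every node is within distance $\ell/200$ of $\pi(\Sigma\cap(I\times Z'))$. Fix such an $\ell\le1$. The two parts of Proposition~\ref{prop:blow}(i) give (C1) and (C2) for large $k$.
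\end{proof}

The next proposition takes the place of the monotonicity formula.

\begin{proposition}[Reduction of the weight]\label{prop:reduce}
Assume that every blow-up is balanced. If there is a crossing of finite weight $\Theta$, then there is one of weight at most $\frac23\Theta$. The same conclusion holds without the assumption within the class of crossings with $Q_k\subset\Omega$.
\end{proposition}

\begin{proof}
\emph{Step 1: Descent to a gap.} Bisect $J_k$ and keep an open half of $Q_k$ of least $\sigma_k$-measure. This preserves (C1) and does not increase the ratio of measure to length. Repeat the bisection. Since $d_k$ is uniformly continuous, (C2) fails after finitely many steps. Replace $Q_k$ by the cylinder preceding the first failure.

We obtain a crossing of weight at most $\Theta$ and, for each $k$, a cross-section of $Q_k$ that contains no center of a rough ball of radius $\ell_k/200$. Identify $J_k$ with $(0,1)$. There are only forty possible positions for this cross-section. Along a subsequence, its position $s_0\in(0,1)$ is therefore independent of $k$.

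\emph{Step 2: Choice of a side.} Along a further subsequence, the $\sigma_k$-measures of the parts of $Q_k$ to the left and to the right of $s_0$, divided by $\ell_k$, converge to $\Theta^-$ and $\Theta^+$. Put $l^-=s_0-0.07$ and $l^+=1-s_0-0.07$. Then $\Theta^-+\Theta^+\le\Theta$ and $l^-+l^+=0.86$. For one of the two signs, we thus have
\begin{equation}\label{side}
l^\pm>0\qquad\text{and}\qquad\Theta^\pm\le l^\pm\,\Theta/0.86.
\end{equation}
By symmetry, we may assume that it is the minus sign.

Choose a node $s_1\in[s_0-0.06,s_0-0.01)$ and a rough ball as in (C2) at this node. Translate and rescale by $\ell_k$ so that $J_k$ becomes $(0,1)$ and the ball is centered at $(s_1,0)$. Along a subsequence, the rescaled discs converge to a disc, a half-plane, or the plane, denoted by $Z$. We obtain a blow-up on $U=(0,1)\times Z$. It is balanced, either by assumption or because $Q_k\subset\Omega$ implies $U\subset G$. By Proposition~\ref{prop:blow}(i),
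\begin{equation}\label{gap}
s_0\notin\pi(\Sigma),\qquad\pi(\Sigma)\cap[l^-,s_0)\ne\emptyset.
\end{equation}

\emph{Step 3: Every slice over $I=(0,l^-)$ meets $\Sigma$.} By (C1) and Proposition~\ref{prop:blow}(i), the set $\Sigma$ has distance at least $1/2$ from $(0,1)\times\partial Z$. The definition of $\Sigma$ and the finiteness of $\sigma$ show that $\Sigma$ is bounded over every compact subinterval of $(0,1)$. Over such an interval, $\Sigma$ is thus a compact subset of $U$. In particular, $\pi(\Sigma)$ is closed in $(0,1)$, and test fields for $\di R=0$ need no lateral cutoff.

Suppose that some $s\in I$ does not belong to $\pi(\Sigma)$. The part of $\Sigma$ between $s$ and $s_0$ is then compact and has positive distance from the rest. Test with a field that equals $x$ near this part and vanishes near the rest. By~\eqref{R}, this part is $\nu$-null. By Proposition~\ref{prop:blow}(ii), it is empty, contrary to~\eqref{gap}.

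\emph{Step 4: Almost every slice over $I$ meets $\Sigma$ at least twice.} Test $\di R=0$ with $\phi(x_1)e_i$. This shows that the push-forward $\pi_\#R_{i1}$ is a constant multiple of Lebesgue measure on $(0,1)$. It vanishes near $s_0$, so
\begin{equation}\label{flux}
\pi_\#R_{i1}=0,\qquad i=1,2,3.
\end{equation}
Let $E\subset I$ be the set over which $\Sigma$ has exactly one point. It is a Borel set, because the set over which there are at least two points is $\sigma$-compact. Let $\Sigma_E=\Sigma\cap\pi^{-1}(E)$. Every compact $A\subset\Sigma_E$ equals $\Sigma\cap\pi^{-1}(\pi(A))$, and so $R_{i1}(A)=0$ by~\eqref{flux}. Writing $R=R_0\,\nu$ with a bounded density $R_0$, we conclude that $R_0e_1=0$ holds $\nu$-almost everywhere on $\Sigma_E$.

Suppose that $E$ has positive measure. By~\eqref{length}, $\nu$-null subsets of $\Sigma$ project onto Lebesgue null sets. We can therefore choose a $\nu$-Lebesgue point $x\in\Sigma_E$ of $R_0$ such that
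\[
R_0(x)e_1=0,\qquad\tr R_0(x)\ge\kappa/2,\qquad\pi_\#\nu\text{ has a finite derivative at }x_1.
\]
Along a sequence $t\to0$, the measures $A\mapsto t^{-1}\nu(x+tA)$ converge to a measure $\nu_0$ on $\R^3$. Proposition~\ref{prop:blow}(ii) and the finite derivative give
\begin{equation}\label{tangent}
\nu_0(\overline B_1(0))\ge1,\qquad\nu_0\big((-2,2)\times\R^2\big)<\infty.
\end{equation}
The corresponding rescalings of $R$ converge to $R_0(x)\nu_0$, which is divergence free. Hence $\nu_0$ is invariant under translations along each row of $R_0(x)$. Some row is nonzero, and all rows are orthogonal to $e_1$. This contradicts~\eqref{tangent}. Thus, $E$ is a null set.

\emph{Step 5: Conclusion.} By~\eqref{side}, $\sigma(I\times Z)\le|I|\,\Theta/0.86$. Hence $\theta\le\Theta/0.86$ on a subset of $I$ of positive measure. Proposition~\ref{prop:cross} with $j=2$ yields a crossing of weight at most $\frac23\Theta$, since $1/1.72<2/3$. The new cylinders lie in the old ones for large $k$, so the property $Q_k\subset\Omega$ is preserved.
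\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Suppose first that some blow-up has a point in $\Sigma\cap G$. Shrinking $U$ to a small ball around this point gives a balanced blow-up with $U\subset G$ and $\Sigma\ne\emptyset$. Propositions~\ref{prop:proj} and~\ref{prop:cross} provide a coordinate direction and a crossing of finite weight with $Q_k\subset\Omega$. Finitely many applications of Proposition~\ref{prop:reduce} contradict~\eqref{lower}.

Therefore, $\Sigma\subset\partial G$ in every blow-up, and every blow-up is balanced. The same three propositions now apply without the restriction $Q_k\subset\Omega$. They show that $\Sigma=\emptyset$ in every blow-up.

Finally, take $y_k=x_k$, $\rho_k=r_k$, and $U=B_1(0)$. By Proposition~\ref{prop:blow}(i), the ball $B_{r_k/2}(x_k)$ is not rough for large $k$ in a subsequence. This contradicts the choice of $B^k$.
\end{proof}

\begin{remark}[Scale-invariant interior version]\label{rem:scale}
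Apply the theorem in the unit ball with $x=0$ and $r=\eps^2/2$, and rescale. For every $r>0$ and $d\in H^2(B_r(x);\Sp)$, the conditions $\int|\nabla d|^2\le\eps r$ and $r\int|m|^2\le\eps^2/2$ imply $\osc_{B_{r/2}(x)}d\le\eta$. If $\eta\le\eta_0$ and $\eps$ is small, Proposition~\ref{prop:H2} also gives $\int_{B_{r/4}(x)}|\nabla^2d|^2\le C/r$.
\end{remark}

\section{Formation of singularities}\label{sec:sing}
\subsection{The molecular field controls the homotopy class}
Closeness in $H^1$ alone does not determine the homotopy class of a director field in three dimensions. Together with a bound on the molecular field, it does.

\begin{proposition}\label{prop:gap}
\begin{enumerate}
\item[(i)] Let $\tilde d\in C^\infty(\overline\Omega;\Sp)$. There is $\gamma>0$ such that every $d\in H^2(\Omega;\Sp)$ with $d=\tilde d$ on $\partial\Omega$ and
\[
\|\nabla(d-\tilde d)\|^2\,(1+\|m\|^2)\le\gamma
\]
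satisfies $|d-\tilde d|\le1$. In particular, $d$ is homotopic to $\tilde d$ relative to $\partial\Omega$.
\item[(ii)] There is $\gamma>0$ such that every unit vector field with $d-a\in H^2(\R^3)$ and $\|\nabla d\|^2\|m\|^2\le\gamma$ satisfies $|d-a|\le1$. In particular, its Hopf invariant vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\eta=1/4$, a small $\beta\in(0,\eps^2)$, and then $\gamma$ much smaller than $\beta$.

(i) Let $r=\beta/(1+\|m\|^2)$. For every $x\in\overline\Omega$,
\[
\int_{\Omega\cap B_r(x)}|\nabla d|^2\,dx\le2\gamma r/\beta+Cr^3\le\eps r.
\]
By Theorem~\ref{thm:reg}, $d$ oscillates by at most $1/4$ on $B_{r/2}(x)$. So does $\tilde d$, since $\beta$ is small. The embedding $H^1_0\subset L^6$ bounds the mean of $|d-\tilde d|$ over $\Omega\cap B_{r/2}(x)$ by $Cr^{-1/2}\|\nabla(d-\tilde d)\|\le C(\gamma/\beta)^{1/2}\le1/4$. Thus, $|d-\tilde d|\le1$. Normalizing the linear interpolation gives the homotopy.

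(ii) For nonconstant $d$, take $r=\|\nabla d\|^2/\beta$. Then $r\|m\|^2\le\gamma/\beta$, and Remark~\ref{rem:scale} applies on every ball of radius $r$. The mean of $|d-a|$ over a ball of radius $r/2$ is at most $C\beta^{1/2}\le1/4$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
The Hopf invariant of $d(t)$ is constant in time. In case (i), Proposition~\ref{prop:gap}(ii) gives $\|m\|^2\ge c/\E$. By~\eqref{energy}, $\frac{d}{dt}\E^2\le-c$, and so $T\le C\E_0^2$.

In case (ii), Proposition~\ref{prop:gap}(i) with $\tilde d\equiv a$ and estimate~\eqref{poho} give
\[
\|\nabla d\|^2(1+\|m\|^2)\ge\gamma,\qquad\|\nabla d\|^2\le C\|m\|^2.
\]
Hence $\|m\|\ge c$, and then $\|m\|^2\ge c/\E$. The second inequality and Poincar\'e's inequality also give $\E\le C(\|\nabla v\|^2+\|m\|^2)$. Now~\eqref{energy} yields $\frac{d}{dt}\E\le-c(\E+\E^{-1})$, that is, $\frac{d}{dt}\log(1+\E^2)\le-2c$.
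\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Choose a smooth map $b:\partial\Omega\times[0,1]\to\Sp$ that equals $a$ outside a small three-dimensional ball in $\partial\Omega\times(0,1)$ and represents a generator of $\pi_3(\Sp)$ on this ball. Set $b=a$ for $t\in[1,\tau]$ and extend with period $\tau>1$.

By~\eqref{poho}, the right-hand side of~\eqref{energy} is at most $C(1+\|m\|)$, and $\E\le C(1+\|\nabla v\|^2+\|m\|^2)$. Therefore,
\[
\E(t)\le e^{-ct}\E_0+C_1,
\]
with $c$ and $C_1$ independent of $\tau$. In particular, $\E(t)\le C_1+1$ for $t\ge t_1=c^{-1}\log(1+\E_0)$. Choose $\tau$ so that $\tau-1$ exceeds the bound of Theorem~\ref{thm:hopf}(ii) for the energy $C_1+1$.

Suppose that $T\ge t_1+3\tau$. Then $[t_1,T]$ contains two consecutive periods. During the part of each period in which $b\equiv a$, the Hopf invariant vanishes by Theorem~\ref{thm:hopf}(ii). Let $[t_2,t_2+1]$ be the interval between these two parts. The director is continuous on the four-dimensional ball $\overline\Omega\times[t_2,t_2+1]$, so its restriction to the boundary sphere is null-homotopic. Its restrictions to the top and the bottom can be deformed to $a$ relative to $\partial\Omega$. The resulting map has Hopf invariant $\pm1$ by the choice of $b$, a contradiction.
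\end{proof}

\subsection{Generic data}
The next estimate is a relative energy inequality in the spirit of~\cite{La2}. We compare with a state that is frozen in time, so no existence result for strong solutions is needed.

\begin{proposition}\label{prop:trap}
Let $(\tilde v,\tilde d)\in\mathcal S$ and $N\in\mathbb N$. There is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. If a generalized solution of class $N$ satisfies
\[
\|v(0)-\tilde v\|^2+\|d(0)-\tilde d\|_{H^1}^2\le\delta,
\]
and all times in $[\delta,2\delta]$ are regular, then $d(\delta)$ is homotopic to $\tilde d$ relative to $\partial\Omega$.
\end{proposition}

\begin{proof}
Let $\delta\le1$. Constants may depend on $\tilde v$, $\tilde d$, and $N$. Put $u=d-\tilde d$, and let $\tilde q$ be given by~\eqref{m} for $\tilde d$. Since $W$ is quadratic in $S$,
\[
W(d,\nabla d)=W(d,\nabla\tilde d)+W_S(d,\nabla\tilde d):\nabla u+W(d,\nabla u).
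\]
Expand the first two terms in $h$ around $\tilde d$. The remainder is bounded by $C|u|^2+C|u||\nabla u|$, and the terms linear in $u$ integrate to $(\tilde q,u)$. For a large constant $C_0$, set
\[
\Lambda(t)=(v-\tilde v,\tilde v)+(\tilde q,u)-C_0\|u\|^2.
\]
The expansion gives, for almost every $t$,
\begin{equation}\label{rel}
\E(v,d)\ge\E(\tilde v,\tilde d)+\Lambda(t)+\tfrac\kappa4\|\nabla u\|^2,\qquad\E_0\le\E(\tilde v,\tilde d)+\Lambda(0)+C\delta.
\end{equation}

Equation~\eqref{dir} and the energy bound imply
\[
\|\partial_td\|_{L^1}\le C(1+\|\nabla v\|+\|m\|),\qquad|T^L|\le C(|\nabla v|+|m|).
\]
We also have $|u|\le2$. Testing~\eqref{mom} with $\tilde v$, we see that $\Lambda$ is absolutely continuous with
\[
|\Lambda'|\le C(1+\|\nabla v\|+\|m\|)\le C+\tfrac\alpha2\big(\|\nabla v\|^2+\|m\|^2\big).
\]
Combining this with~\eqref{enin} and~\eqref{rel} yields
\[
\|\nabla u(t)\|^2+\int_0^t\|m\|^2\,ds\le C(\delta+t)\qquad\text{for almost every }t.
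\]
Hence there is $t\in(\delta,2\delta)$ at which $d(t)\in H^2$, $m(t)$ is its molecular field, $\|m(t)\|^2\le C$, and $\|\nabla u(t)\|^2\le C\delta$. For small $\delta$, Proposition~\ref{prop:gap}(i) shows that $d(t)$ is homotopic to $\tilde d$. By continuity, so is $d(\delta)$.
\end{proof}

\begin{proposition}\label{prop:insert}
Every $\tilde d\in C^\infty(\overline\Omega;\Sp)$ is a limit in $H^1$ of smooth unit vector fields that have the same boundary values and are not homotopic to $\tilde d$ relative to $\partial\Omega$.
\end{proposition}

\begin{proof}
By a homotopy supported in an interior ball of radius $2\rho$, make $\tilde d$ constant on the concentric ball of radius $\rho$. Insert there a rescaled copy of a fixed smooth generator of $\pi_3(\Sp)$. The resulting field $d'$ satisfies $\|d'-\tilde d\|_{H^1}^2\le C\rho$.

We use Pontryagin's theorem~\cite{Po}. On a closed connected oriented three-manifold $Y$, the group $\pi_3(\Sp)=\mathbb Z$ acts on the homotopy classes of maps $f:Y\to\Sp$ by such insertions. The stabilizer of $f$ is $\{2(\beta\cup f^*\omega)[Y]:\beta\in H^1(Y;\mathbb Z)\}$, where $\omega$ generates $H^2(\Sp;\mathbb Z)$. In particular, inserting a generator always changes the class.

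Let $Y$ be the double of $\overline\Omega$, and let $f=\tilde d$ on both copies. A homotopy from $d'$ to $\tilde d$ relative to $\partial\Omega$ would show that the generator stabilizes $f$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Consider the data for which every generalized solution of class $N$ defined on $[0,1/N)$ has a singular time in $(0,1/N)$. Let $\mathcal O_N$ be the interior of this set in $\mathcal X$. We claim that $\mathcal O_N$ is dense.

Fix $z=(\tilde v,\tilde d)\in\mathcal S$ and an arbitrarily small $\delta<\min\{\delta_0(z),1/(2N)\}$. By Proposition~\ref{prop:insert}, there is $z'=(\tilde v,d')\in\mathcal S$ within distance $\sqrt\delta/2$ of $z$ such that $d'$ is not homotopic to $\tilde d$. Choose $0<\delta'\le\min\{\delta_0(z'),\delta/4\}$.

Every datum within distance $\sqrt{\delta'}$ of $z'$ is within distance $\sqrt\delta$ of $z$. Suppose that a solution of class $N$ with such a datum has no singular time in $(0,1/N)$. By Proposition~\ref{prop:trap}, $d(\delta')$ is homotopic to $d'$, and $d(\delta)$ is homotopic to $\tilde d$. The solution itself is a homotopy from $d(\delta')$ to $d(\delta)$, a contradiction. Thus, $z'\in\mathcal O_N$, which proves the claim.

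Since $\|T^E\|_{L^1}\le C\E_0$, all strong solutions belong to one fixed class $N_0$. Assertion (i) follows with $N\ge\max\{N_0,1/T\}$. By Baire's theorem, $\bigcap_N\mathcal O_N$ is a dense $G_\delta$ set. Every generalized solution is of class $N$ for all large $N$, which gives (ii).
\end{proof}

\section{Additional properties of director fields}\label{sec:add}
Two standard consequences of small-energy regularity for harmonic maps now hold for all Frank constants. In this section, $\eps$ is a sufficiently small constant corresponding to $\eta=\eta_0$.

\begin{proposition}[Compactness]
Let $d_k\in H^2(\Omega;\Sp)$ with $d_k=b$ on $\partial\Omega$, and let $\|\nabla d_k\|+\|m_k\|$ be bounded. There is a closed set $\Sigma\subset\overline\Omega$ with $\Ha(\Sigma)\le C\sup_k\|\nabla d_k\|^2$ such that a subsequence converges weakly in $H^2_{\rm loc}(\overline\Omega\setminus\Sigma)$.
\end{proposition}

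\begin{proof}
Pass to a subsequence with $|\nabla d_k|^2dx\stackrel{*}{\rightharpoonup}\sigma$, and put $r_1=\eps^2/(1+\sup_k\|m_k\|^2)$. Let $\Sigma$ consist of the points with $\sigma(\overline B_r(x))\ge\eps r$ for all $r\le r_1$. This set is closed, and its length is bounded as in~\eqref{length}. Near every other point, Theorem~\ref{thm:reg} and Proposition~\ref{prop:H2} bound $d_k$ in $H^2$.
\end{proof}

In the terminology of~\cite{La1}, the generalized gradient Young measure of such a sequence has a Dirac mass as its oscillation part. Its concentration part is carried by a set of finite length.

\begin{proposition}[Liouville theorem]
Let $d\in H^2_{\rm loc}(\R^3;\Sp)$ satisfy $m=0$ and
\[
\liminf_{r\to\infty}\frac1r\int_{B_r(0)}|\nabla d|^2\,dx<\eps.
\]
Then $d$ is constant.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:scale}, $\int_{B_{r/4}(0)}|\nabla^2d|^2\le C/r$ along a sequence $r\to\infty$. Thus, $d$ is affine and bounded.
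\end{proof}

\end{document}
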